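\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmKM}{Theorem KM (Kleinbock--Merrill)}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\bb}{\mathbf b}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}

\title{\bf Rational points on spheres, quasi-independence\\ and Duffin--Schaeffer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khintchine's theorem for approximation by rational points on the sphere $S^n$ is known under monotonicity or regularity assumptions on the approximating function $\psi$. We remove these assumptions for every $n\ge2$, and so establish the analogue of the Duffin--Schaeffer conjecture for spheres. If $N(q)$ is the number of rational points of $S^n$ with exact denominator $q$, then almost every point is $\psi$-approximable precisely when $\sum N(q)\psi(q)^n$ diverges. The statement is false for $n=1$. We deduce a Hausdorff measure version and the analogue of Catlin's conjecture. The main ingredient is a bound of the correct order for the number of close pairs of rational points whose denominators lie in arbitrary sets.
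\end{abstract}

\tableofcontents

\section{Introduction}

Let $S^n$ be the unit sphere in $\R^{n+1}$ and let $\sigma$ be its rotation invariant probability measure. For $q\in\N$ let
\[
\cP_q:=\{x\in\Z^{n+1}:\ |x|=q,\ \gcd(x)=1\},\qquad N(q):=\#\cP_q ,
\]
where $|\cdot|$ is the Euclidean norm. The rational points of $S^n$ with exact denominator $q$ are the points $x/q$ with $x\in\cP_q$. Given $\psi:\N\to\R_{\ge0}$, consider the limsup set
\[
W_n(\psi):=\big\{\alpha\in S^n:\ |\alpha-x/q|<\psi(q)\text{ for infinitely many }(q,x)\text{ with }x\in\cP_q\big\}.
\]
By the convergence Borel--Cantelli lemma, $W_n(\psi)$ is null unless
\begin{equation}\label{div}
\sum_{q=1}^\infty N(q)\psi(q)^n=\infty .
\end{equation}
The basic result in the opposite direction is the following \cite{KleMer}.

\begin{thmKM}
Suppose that $q\psi(q)$ is non-increasing. Then $\sigma(W_n(\psi))$ is $0$ or $1$ according as $\sum_q q^{n-1}\psi(q)^n$ converges or diverges.
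\end{thmKM}

This was extended to quadrics by Fishman, Kleinbock, Merrill and Simmons \cite{FKMS}, and there are quantitative versions due to Alam and Ghosh \cite{AG} and Kelmer and Yu \cite{KY}. These works use homogeneous dynamics or lattice point counting on the light cone. They treat all denominators of a given order of magnitude together, and accordingly they need $\psi$ to be monotonic or regular.

In $\R^n$ such assumptions are unnecessary. Duffin and Schaeffer \cite{DS} showed that Khintchine's theorem on the line fails for general $\psi$, and conjectured the correct statement for reduced fractions. This was proved by Koukoulopoulos and Maynard \cite{KouMay}, the higher dimensional problems having been settled by Gallagher \cite{Gal} and by Pollington and Vaughan \cite{PV}. Monotonicity has recently been removed from the inhomogeneous theorem in the plane \cite{AHR} and from the multiplicative theorem \cite{HR}. This leaves the corresponding problem for spheres.

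\medskip
\textbf{Question:} \emph{Does \eqref{div} imply that $\sigma(W_n(\psi))=1$ for an arbitrary function $\psi$?}
\medskip

In $\R^n$ the points with a given denominator form a lattice, and overlaps between two denominators are counted with the Chinese Remainder Theorem. On the sphere there is no such structure. The sets $\cP_q/q$ become equidistributed, but this says nothing at the scale of their mean spacing. Furthermore, the overlap estimates must be correct up to a constant factor, since \eqref{div} may diverge arbitrarily slowly.

We answer the Question in every dimension. The results are stated in \S\ref{new}. In \S\ref{main} they are reduced to a single estimate for close pairs, which is proved in \S\ref{overlap} and \S\ref{second}. The hardest case is $n=2$.

\section{New results on Duffin--Schaeffer for spheres}\label{new}

\subsection{Results for reduced points}

\begin{theorem}[Duffin--Schaeffer for spheres]\label{T1}
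Let $n\ge2$ and let $\psi:\N\to\R_{\ge0}$ be arbitrary. Then $\sigma(W_n(\psi))=1$ if \eqref{div} holds, and $\sigma(W_n(\psi))=0$ otherwise.
\end{theorem}

The series in \eqref{div} is explicit. Let $\chi$ be the non-principal character modulo $4$, and call $q$ \emph{admissible} if $N(q)>0$. By the classical formulae for sums of squares \cite{Gro}, the admissible $q$ are the odd integers if $n=2$, the integers not divisible by $4$ if $n=3$, and all positive integers if $n\ge4$. For admissible $q$,
\begin{equation}\label{Nq}
N(q)\asymp q^{n-1}\theta(q),\qquad\text{where}\quad
\theta(q):=\begin{cases}\prod_{p\mid q}(1-\chi(p)/p)&\text{if }n=2,\\[.5ex]
\prod_{p\mid q}(1+1/p)&\text{if }n=3,\\[.5ex]
1&\text{if }n\ge4.\end{cases}
\end{equation}

\begin{rem}
Theorem~\ref{T1} is false for $n=1$. In that case $N(p)=8$ for every prime $p\equiv1\pmod 4$. Choose such primes $p_1<p_2<\dots$ along which the eight points converge, put $\psi(p_k)=1/k$, and put $\psi=0$ elsewhere. Then \eqref{div} holds, but $W_1(\psi)$ is finite.
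\end{rem}

The Mass Transference Principle for metric spaces \cite[Theorem~3]{BV} applies to $S^n$. Combining it with Theorem~\ref{T1} for the function $f(\psi)^{1/n}$ gives the divergence part of the following statement. The convergence part follows from the natural cover.

\begin{corollary}
Let $n\ge2$, let $\psi(q)\to0$, and let $f$ be a dimension function such that $r^{-n}f(r)$ is monotonic. Then the Hausdorff measure $\mathcal H^f(W_n(\psi))$ is $0$ or $\mathcal H^f(S^n)$ according as $\sum_qN(q)f(\psi(q))$ converges or diverges.
\end{corollary}

\subsection{Results without the coprimality condition}

Define $W_n^*(\psi)$ in the same way as $W_n(\psi)$, but allow all $x\in\Z^{n+1}$ with $|x|=q$.

\begin{theorem}[Catlin's criterion for spheres]\label{T2}
Let $n\ge2$, let $\psi(q)\to0$, and put $\psi^*(d):=\max\{\psi(q):d\mid q\}$.
\begin{itemize}
\item[\rm(i)] $\sigma(W_n^*(\psi))$ is $0$ or $1$ according as $\sum_dN(d)\psi^*(d)^n$ converges or diverges.
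\item[\rm(ii)] If $n\ge4$, this series may be replaced by $\sum_qq^{n-1}\psi(q)^n$.
\item[\rm(iii)] If $n=2$, this replacement is not valid, even for $\psi$ supported on odd integers.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T2} modulo Theorem~\ref{T1}]
Since $\psi(q)\to0$, the sets $W_n^*(\psi)$ and $W_n(\psi^*)$ differ only in rational points. This gives (i). Part (ii) follows from \eqref{Nq}, the inequalities $\psi(d)^n\le\psi^*(d)^n\le\sum_{q:\,d\mid q}\psi(q)^n$, and the bound $\sum_{d\mid q}d^{n-1}\ll q^{n-1}$.

For (iii) we adapt the example in \cite{DS}. Take pairwise coprime squarefree integers $P_k$, composed of primes $p\equiv1\pmod4$, with $\prod_{p\mid P_k}(1+1/p)\ge2^k$. Put $\psi(q)^2=2^{-k}/P_k$ if $1<q\mid P_k$, and $\psi=0$ elsewhere. Then $\sum q\psi(q)^2=\infty$. On the other hand $\sum_{d\mid P_k}N(d)\ll P_k$, so the series in (i) converges.
\end{proof}

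\section{Proof of Theorem~\ref{T1}}\label{main}

\subsection{Notation}

From now on $n\ge2$ is fixed. The letter $p$ denotes a prime and $v_p$ the $p$-adic valuation. We write $\tau$, $\omega$ and $\mu$ for the usual arithmetic functions, $(a,b)$ for the greatest common divisor, and
\[
\rho(m):=\sum_{d\mid m}\chi(d),\qquad c_f(m):=\sum_{\substack{a\bmod f\\(a,f)=1}}e^{2\pi iam/f}.
\]
Thus $\rho(m)$ is the number of ideals of norm $m$ in $\Z[i]$. We use $\E$ for the mean of a periodic function of one or more integer variables, or equivalently for integration against Haar measure on powers of $\widehat\Z=\prod_p\Z_p$. Bounds involving $\ve$ hold for every $\ve>0$. The constant $C$ may change from line to line. Both $C$ and the implied constants may depend on $n$, $\ve$ and the parameter $\delta$ below.

\subsection{Auxiliary statements}

No zero-one law is needed. Beresnevich, Hauke and Velani \cite[Theorems~5--7]{BHV} showed that quasi-independence on average yields full measure when the sets involved are also equidistributed. We use this principle in the following $L^2$ form.

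\begin{lemma}\label{BC}
Let $Z_k\ge0$ be a bounded sequence in $L^2(\sigma)$ such that $\int\phi Z_k\,d\sigma\to\int\phi\,d\sigma$ for every continuous $\phi$. Then for almost every $\alpha$ we have $Z_k(\alpha)>0$ for infinitely many $k$.
\end{lemma}

\begin{proof}
By density the convergence holds for all $\phi\in L^2(\sigma)$. Apply it to the indicator of the set on which $Z_k=0$ for all $k\ge k_0$. This set is therefore null.
\end{proof}

\begin{lemma}\label{equi}
The sets $\cP_q/q$ become equidistributed on $S^n$ as $q\to\infty$ through admissible values.
\end{lemma}

For $n=2$ this is proved by Duke \cite{Duke}. For $n\ge3$ and a spherical harmonic $P$ of positive degree, the Weil bound for coefficients of cusp forms gives $\sum_{|x|=q}P(x/q)\ll_P q^{n/2+\ve}$; see \cite[Chapter~11]{Iwa}. The lemma then follows from M\"obius inversion and \eqref{Nq}.

We now come to the main estimate. Let
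\[
R(q,q',j):=\#\{(x,y)\in\cP_q\times\cP_{q'}:\ x\cdot y=qq'-j\}.
\]
A pair counted here satisfies $|x/q-y/q'|^2=2j/(qq')$, so distinct points correspond to $j\ge1$. Put
\[
K_J(q,q'):=\frac{1}{(qq')^{n/2-1}J^{n/2}}\sum_{1\le j\le J}R(q,q',j).
\]
For independent random points the expected order of $K_J(q,q')$ would be $\theta(q)\theta(q')$.

\begin{proposition}[Close pairs]\label{P}
Let $0<\delta<1/10$. Let $Q,Q',J\in\N$ satisfy $Q\le Q'\le JQ^2$ and $J\le QQ'$. Let $\cS\subset[Q,2Q)$ and $\cS'\subset[Q',2Q')$ be non-empty sets of admissible integers, and put $\beta:=\#\cS\,\#\cS'/(QQ')$. Then
\begin{equation}\label{key}
\sum_{q\in\cS,\,q'\in\cS'}K_J(q,q')\ \ll\sum_{q\in\cS,\,q'\in\cS'}\theta(q)\theta(q')\ +\ QQ'\,J^{-1/200}\beta^{1-2\delta}.
\end{equation}
\end{proposition}

It is essential that the exponent of $J$ does not depend on $\delta$, and that no logarithm of $Q'$ appears. We first show that the proposition suffices.

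\subsection{Proof of Theorem~\ref{T1} modulo Proposition~\ref{P}}

Assume \eqref{div}, and restrict throughout to admissible $q$. Replace $\psi$ by $\min\{\psi,N^{-1/n}\}$, and then discard all $q$ with $\psi(q)<q^{-3/2}$. By \eqref{Nq}, these changes preserve \eqref{div}, and now $\psi(q)\to0$. For a finite set $\cT$ of remaining denominators write
\[
m(\cT):=\sum_{q\in\cT}N(q)\psi(q)^n,\qquad
Z_\cT:=\sum_{q\in\cT}\sum_{x\in\cP_q}\one_{B(x/q,\,\psi(q))}.
\]
Choose finite sets $\cT_k$ with $\min\cT_k\to\infty$ and $1\le m(\cT_k)\le2$. Then $\int Z_{\cT_k}\,d\sigma\asymp1$. By Lemma~\ref{equi}, the functions $Z_{\cT_k}/\int Z_{\cT_k}\,d\sigma$ satisfy the convergence hypothesis of Lemma~\ref{BC}. So it is enough to show that $\int Z_\cT^2\,d\sigma\ll1$ for $\cT=\cT_k$ and large $k$. The overlaps of balls with themselves contribute $O(1)$.

Partition $\cT$ into the classes
\[
\cS(Q,U):=\{q\in\cT:\ Q\le q<2Q,\ \ U/(2Q)<\psi(q)\le U/Q\},
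\]
where $Q\ge1$ and $U$ are integral powers of $2$. Consider non-empty classes $\cS=\cS(Q,U)$ and $\cS'=\cS(Q',U')$ with $Q\le Q'$, and put
\begin{equation}\label{J}
J:=8QQ'\max\{U/Q,\,U'/Q'\}^2\ \ge\ 8UU'.
\end{equation}
Two distinct balls from these classes can meet only if $1\le j\le J$. We may therefore assume that $J\ge1$. We have $J\le QQ'$ for large $k$, and $J\ge Q'/Q^2$ because $\psi(q)\ge q^{-3/2}$. Each intersection has measure $\ll\min\{U/Q,U'/Q'\}^n$. By Proposition~\ref{P} and \eqref{Nq}, the two classes contribute
\begin{equation}\label{classes}
\ll\frac{(UU')^n}{QQ'}\sum_{q\in\cS,\,q'\in\cS'}K_J(q,q')\ll m(\cS)m(\cS')+(UU')^nJ^{-1/200}\beta^{1-2\delta}.
\end{equation}
The first terms sum to at most $m(\cT)^2\le4$.

Every fixed power of $1/\theta$ has bounded mean on $[Q,2Q)$. Hence H\"older's inequality gives $m(\cS)\gg U^n(\#\cS/Q)^{1+\delta}$. Define $\gamma>0$ by $1-\gamma=(1-2\delta)/(1+\delta)$, and fix $\delta$ so small that $n\gamma<1/400$. Since $m(\cS),m(\cS')\le2$, the last term in \eqref{classes} is
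\[
\ll J^{-1/200}(UU')^{n\gamma}\big(m(\cS)m(\cS')\big)^{1-\gamma}\ll J^{-1/200}(UU')^{n\gamma}\big(m(\cS)+m(\cS')\big).
\]
This bound and \eqref{J} are symmetric in the two classes. Given $Q,U,U'$ and $J$, at most two values of $Q'$ satisfy \eqref{J}. Also $J\ge1$ and $UU'\le J$ are powers of $2$. So these terms sum to
\[
\ll\sum_\cS m(\cS)\sum_JJ^{n\gamma-1/200}\ll1 .
\]
This completes the proof.\qed

\section{Basic overlap estimates}\label{overlap}

In this section $q$ and $q'$ are admissible, and
\[
M:=qq',\qquad 1\le j\le M,\qquad D:=j(2M-j).
\]
The number $D$ is the Gram determinant of any pair counted by $R(q,q',j)$. Counting such pairs is a classical problem, going back to Venkov and Pall for $n=2$ and to Siegel \cite{Sie} in general. Bourgain, Rudnick and Sarnak \cite{BRS} used the Venkov--Pall formula to study close pairs on a single sphere in $\R^3$. We need versions in which the factors at primes dividing $M$ are correct to first order.

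\subsection{Spheres of dimension at least three}

The following standard bound is proved in the appendix.

\begin{lemma}\label{Lone}
Let $\chi_1$ be a real non-principal character modulo $k$, and let $y\ge k^4$. Then $L(1,\chi_1)\ll\prod_{p\le y}(1+\chi_1(p)/p)$.
\end{lemma}

\begin{lemma}[Overlap estimate for $n\ge3$]\label{R3}
Let $n\ge3$ and $X\ge2M$. There is a constant $C_0=C_0(n)$ such that
\[
R(q,q',j)\ll D^{n/2-1}\,\theta(M)\Big(\sum_{g\mid j}\lambda(g)\Big)\exp\Big(\sum_{2<p\le X^8}\frac{\xi_p}{p}\Big),
\]
where
\[
\xi_p:=\one_{p\nmid M}\Big(C_0\one_{p\mid D}+\one_{n=3}\Big(\frac{-D}{p}\Big)\Big).
\]
Here $\lambda$ is a multiplicative function depending only on $q$ and $q'$. It is supported on integers composed of primes dividing $M$, and satisfies $0\le\lambda(p^v)\ll1$ and
\begin{equation}\label{lam}
\theta(M)\sum_g\frac{\lambda(g)}g\ll\theta(q)\theta(q').
\end{equation}
\end{lemma}

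\begin{proof}
\textbf{Case 1: $n\ge4$.} Let $T$ be the prescribed Gram matrix. The number of representations of $T$ by $\Z^{n+1}$ is at most a constant times the weighted average over the genus. By Siegel's theorem \cite{Sie} it is therefore $\ll D^{n/2-1}\prod_p\alpha_p(T)$, where $\alpha_p$ is the local density. In terms of the densities $\alpha_p^*$ of representations of rank two modulo $p$,
\[
\alpha_p(T)=\sum_{k\ge0}p^{-k(n-2)}\sum_{G}\alpha_p^*\big({}^tG^{-1}TG^{-1}\big);
\]
see \cite[\S5.6]{Kit}. Here $G$ runs over the $1+p+\dots+p^k$ left $\mathrm{GL}_2(\Z_p)$-cosets of integral matrices with $v_p(\det G)=k$. Only terms with $p^{2k}\mid D$ can be non-zero.

By Hensel's lemma $\alpha_2^*\ll1$. For odd $p$ it shows that $\alpha_p^*$ is $p^{1-2n}$ times the number of independent pairs $(x,y)$ in $\mathbb F_p^{n+1}$ with the given Gram matrix. Once $x\neq0$ is chosen, $y$ lies on a quadric in an affine hyperplane, and the quadratic part of this quadric has rank at least $n-1\ge3$. The standard point counts for quadrics thus give $\alpha_p^*\le1+O(1/p)$. If the Gram matrix is non-singular modulo $p$, they give $\alpha_p^*=1+O(p^{-2})$. Hence
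\[
R(q,q',j)\ll D^{n/2-1}\prod_{p\mid D}(1+C_0/p).
\]
A prime dividing $M$ divides $D$ if and only if it divides $j$. So we may take $\lambda(p)=C_0/p$ for $p\mid M$, and $\lambda=0$ on all other prime powers.

\medskip
\textbf{Case 2: $n=3$.} Regard $x$ and $y$ as quaternions, and let $z=\bar xy$. Then $z$ has norm $M^2$ and real part $M-j$. Let $g$ be the greatest common divisor of its coordinates. Since $xz=q^2y$ and $z\bar y=q'^2\bar x$, primitivity gives $g\mid(q^2,q'^2)$. Also $g\mid M$, and so $g\mid j$. For given $g$ there are at most $r_3(D/g^2)$ choices of $z$, where $r_3$ counts representations as a sum of three squares.

Let $\mathcal O$ be the Hurwitz order. For odd $p$ we have $\mathcal O\otimes\Z_p\cong M_2(\Z_p)$. The right ideals of this ring that have a given norm and contain $z$ correspond to subgroups of a given order in $\Z/p^a\times\Z/p^b$, where $a=v_p(g)\le b$. There are at most $1+p+\dots+p^a$ such subgroups. At $p=2$ there is one ideal of each norm. Thus $z$ allows at most $24\sum_{d\mid g}d$ choices of $x$, and $x$ then determines $y$.

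By Gauss's theorem and the class number formula, $m$ has $\ll\sqrt m\,L\big(1,(\tfrac{-4m}{\cdot})\big)$ primitive representations as a sum of three squares. Apply this with $m=D/(gd)^2$, sum over $d$, and use Lemma~\ref{Lone}. We obtain
\[
R(q,q',j)\ll\sqrt D\ \tau\big((j,q^2,q'^2)\big)\prod_{p\mid D}\Big(1+\frac{C_0}p\Big)\prod_{2<p\le X^8}\Big(1+\frac1p\Big(\frac{-D}{p}\Big)\Big).
\]
The primes dividing $M$ contribute at most $\theta(M)$ to the last product. Define $\lambda$ by
\[
\sum_{g\mid j}\lambda(g)=\tau\big((j,q^2,q'^2)\big)\prod_{p\mid(j,M)}(1+C_0/p).
\]
Then $\lambda(p)=\one_{p\mid(q,q')}+O(1/p)$. So $\sum\lambda(g)/g\ll\theta((q,q'))$, which gives \eqref{lam}.
\end{proof}

\subsection{The two-dimensional sphere}

Let $\tilde\rho\ge\rho$ be the multiplicative function with $\tilde\rho(2^v)=1$ and, for odd $p$,
\[
\tilde\rho(p)=1+\chi(p),\qquad\tilde\rho(p^v)=v^2\quad(v\ge2).
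\]
Put $\kappa_p:=\one_{p\mid q}+\one_{p\mid q'}$. Let $a=a_{q,q'}$ be the multiplicative function with $a(2^v)=1$ and, for odd $p$,
\[
a(p)=(1+\chi(p))\Big(1-\frac{\kappa_p}2\Big),\qquad
a(p^v)=\begin{cases}v+1&\text{if }v\ge2,\ \kappa_p\le1,\\
p/4+3&\text{if }v=2,\ \kappa_p=2,\\
2(v+1)p^{\lfloor v/2\rfloor}&\text{if }v\ge3,\ \kappa_p=2.\end{cases}
\]

\begin{lemma}[Overlap estimate for $n=2$]\label{R2}
If $n=2$, then $R(q,q',j)\ll a(j)\,\tilde\rho(2M-j)$.
\end{lemma}

\begin{proof}
By stereographic projection,
\[
x/q=\big(2\operatorname{Re}z_1\bar z_2,\ 2\operatorname{Im}z_1\bar z_2,\ |z_1|^2-|z_2|^2\big)/h,
\]
where $\bv=(z_1,z_2)\in\Z[i]^2$ has coprime entries and $h=|\bv|^2$. By coprimality, $4\nmid h$ and no odd prime divides all of $|z_1|^2$, $|z_2|^2$ and $z_1\bar z_2$. Hence $h\in\{q,2q\}$. Associate $\bv'$ and $h'$ with $y$ in the same way, and fix one of the four possibilities for $(h,h')$. Put $u=\det(\bv,\bv')$ and $w=\langle\bv',\bv\rangle$, where the Hermitian product is linear in its first argument. A direct calculation gives
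\[
|u|^2=\frac{hh'}{2M}\,j,\qquad|w|^2=\frac{hh'}{2M}\,(2M-j).
\]

Choose $\bb\in\Z[i]^2$ with $\det(\bv,\bb)=1$, and let $t=\langle\bb,\bv\rangle$. Then $h|\bb|^2=|t|^2+1$. Adding multiples of $\bv$ to $\bb$ changes $t$ by arbitrary multiples of $h$. A basis of $\Z[i]^2$ is determined by its Gram matrix up to the finite group $\mathrm U_2(\Z[i])$. So $t\bmod q$ determines $\bv$ up to $O(1)$ choices, and then $u$ and $w$ determine $\bv'$. Since $\bv'=z\bv+u\bb$ for some $z\in\Z[i]$, we have
\begin{equation}\label{cong}
|t|^2\equiv-1,\qquad w\equiv ut\pmod q .
\end{equation}
Expanding $|\bv'|^2$ also shows that a rational prime dividing both $u$ and $q$ divides $q'$.

It remains to count the ideals $u\Z[i]$ and $w\Z[i]$ and the residues $t$, one odd prime at a time. Write $v=v_p(j)$ and $v'=v_p(2M-j)$. There are $\rho(p^v)\rho(p^{v'})$ choices for the two ideals at $p$. Let $p^k$ be the largest power of $p$ dividing $u$, so that $2k\le v$. If $k=0$, then \eqref{cong} has at most one solution $t$ modulo $p^{v_p(q)}$. If $k\ge1$, it has at most $p^k(1+1/p)$ solutions. Indeed, for split $p$ one of the two components of $t$ has at most $p^k$ possible values, and the norm condition determines the other. For inert $p$, the norm congruence has $p+1$ solutions modulo $p$, and each solution has $p$ lifts to the next power of $p$.

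If $k\ge1$ and $p\mid q$, then $\kappa_p=2$. So the local count is at most $a(p^v)\tilde\rho(p^{v'})$, except possibly in two cases.

\medskip
\textbf{Case 1: $v=1$ and $p\mid M$.} We may assume that $p=\pi\bar\pi$ splits, with $\pi\mid u$. If $p\mid q$, then $\pi\mid w$ by \eqref{cong}. Interchanging $\bv$ and $\bv'$ shows that if $p\mid q'$, then $\bar\pi\mid w$. For $\kappa_p=1$ the local count is thus at most $2v'\le\tilde\rho(p^{v'})$. For $\kappa_p=2$ we have $v'=1$, and the count is zero.

\medskip
\textbf{Case 2: $v=2$ and $\kappa_p=2$.} Here $v'\ge2$, and $p\mid u$ implies $p\mid w$. So the local count is at most $(v'-1)(p+1)+2(v'+1)\le(p/4+3)v'^2$.
\end{proof}

\section{Second moment bounds: proof of Proposition~\ref{P}}\label{second}

\subsection{Preliminaries}

Fix an even integer $k\ge100/\delta$, and put
\[
\eta:=\frac1{1000k},\qquad X:=8Q'^2.
\]
Then $M=qq'\le X/2$. We may assume that $X$ is large. Write $\langle\Phi\rangle$ for the mean of $\Phi$ over all integer pairs $(q,q')\in[Q,2Q)\times[Q',2Q')$. By H\"older's inequality,
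\begin{equation}\label{holder}
\sum_{\cS\times\cS'}|\Phi|\le QQ'\beta^{1-\delta}\big\langle|\Phi|^{1/\delta}\big\rangle^\delta .
\end{equation}
If $\Phi$ has period $L$ in each variable, then
\begin{equation}\label{transfer}
\langle\Phi\rangle=\E\,\Phi+O\big(L\|\Phi\|_\infty/Q\big),
\end{equation}
and similarly for functions of several copies of $q$ and $q'$. The hypothesis $Q'\le JQ^2$ shows that
\begin{equation}\label{balanced}
J\le X^{20\eta}\quad\Longrightarrow\quad Q\gg X^{1/5}.
\end{equation}

We write $\Pi(M)$ for a product of the form $\prod_{p\mid M}(1+Cp^{-1/2})$. We have $\Pi(M)\le\Pi(q)\Pi(q')$, and every fixed power of $\Pi$ has bounded mean on dyadic intervals. By \eqref{holder}, a term $J^{-1/200}\Pi(M)$ in a bound for $K_J(q,q')$ is therefore acceptable in \eqref{key}.

\subsection{Proof of Proposition~\ref{P} for $n\ge3$}

Let $y_i:=2^{2^i}$ for $i\ge0$, and put
\[
B_i:=\sum_{y_i<p\le y_{i+1}}\frac{\xi_p}p\ \ll1 .
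\]
We only use indices with $y_{i+1}\le X^\eta$, since the remaining primes up to $X^8$ have bounded reciprocal sum. Let $I_i=I_i(q,q',j)$ be the indicator of the event $|B_i|>2^{-i}$. By considering the largest $i$ with $I_i=1$, we deduce from Lemma~\ref{R3} that
\begin{equation}\label{blocks}
K_J(q,q')\ll\frac{\theta(M)}J\sum_g\lambda(g)\sum_{\substack{j\le J\\g\mid j}}\Big(1+\sum_iC^iI_i\Big).
\end{equation}

First consider the term $1$ and the indices with $y_{i+1}\le J^{1/10}$. Here we average over $j$. For fixed $q$ and $q'$, the function $\xi_p$ has period $p$ in $j$ and mean $O(1/p)$, because $\sum_{j\bmod p}\big(\frac{j(j-2M)}p\big)=-1$ when $p\nmid2M$. If $\lambda(g)\ne0$, then $\xi_p=0$ for $p\mid g$. Expanding the square, we find for such $g\le\sqrt J$ that
\[
\sum_{j\le J,\ g\mid j}I_i\le4^i\sum_{j\le J,\ g\mid j}B_i^2\ll4^i\Big(\frac J{gy_i}+y_{i+1}^2\Big)\ll\frac{4^iJ}{gy_i}.
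\]
Since $\sum_i(4C)^i/y_i$ converges, these $g$ contribute $\ll\theta(q)\theta(q')$ to \eqref{blocks}, by \eqref{lam}. Trivially, the $g>\sqrt J$ contribute
\[
\ll\theta(M)(\log2J)^CJ^{-1/4}\sum_g\lambda(g)g^{-1/2}\ll J^{-1/5}\Pi(M).
\]

Now suppose that $J^{1/10}<y_{i+1}\le X^\eta$. Here we fix $j\le J$ and average over $(q,q')$. At most $20$ primes in the block divide $j$. For the other primes, $\xi_p$ has period $p$ in $q$ and $q'$ and mean $O(1/p)$. Under $\E$ the $\xi_p$ are independent and bounded, so $\E B_i^k\ll y_i^{-k/2}$. Expand $B_i^k$ and apply \eqref{transfer} to each term. In view of \eqref{balanced}, this gives
\[
\langle B_i^k\rangle\ll y_i^{-k/2}+y_{i+1}^k/Q\ll y_i^{-k/2}.
\]
Hence $\langle I_i\rangle^{\delta/2}\ll1/y_i$. By \eqref{holder} and the Cauchy--Schwarz inequality,
\[
\sum_{\cS\times\cS'}\theta(M)I_i\ll QQ'\beta^{1-\delta}/y_i .
\]
Finally, $\sum_{g\mid j}\lambda(g)\ll J^\ve$ and $y_i>J^{1/20}$. So these blocks contribute $\ll QQ'\beta^{1-\delta}J^{-1/40}$ to \eqref{key}.\qed

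\subsection{A majorant for $\tilde\rho$}

For the rest of this section $n=2$. The preceding argument breaks down, because $\tilde\rho$ is concentrated on a set of density zero and $J$ can be very small compared with $M$. We replace $\tilde\rho$ by a majorant with a short Ramanujan expansion. The construction combines the divisor decomposition of Erd\H os \cite{Erd} with smooth sieve weights as in Green and Tao \cite{GT}. Majorants of this kind for representation functions are due to Matthiesen \cite{Mat}, and the use of their Fourier expansions follows Ramar\'e and Ruzsa \cite{RR}.

\begin{lemma}\label{majorant}
There is a real function
\[
\nu(m)=\sum_{f\le X^\eta,\ f\ \mathrm{odd}}\widehat\nu(f)c_f(m)
\]
with $\nu(m)\ge\tilde\rho(m)$ for $1\le m\le X$, and with the following properties.
\begin{itemize}
\item[\rm(i)] $\nu=\int g\,d\varpi$, where $\varpi$ is a complex measure on a family of multiplicative functions $g$. Each $g$ comes with parameters $s,T\ge1$ and $z=X^{\eta/(9s)}\ge\sqrt3$, and $\int(sT)^A\,d|\varpi|\ll_A1$ for every $A$. We have $g(p^v)=1$ if $p=2$ or $p>z^2$. For the other primes,
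\begin{align}
g(p^v)&\ll v^3\min\{p^\eta,C\}^v&&(v\ge1),\label{g1}\\
g(p^v)&=\tilde\rho(p^v)+O\big(\min\{1,T\log p/\log z\}\big)&&(v=1,2).\label{g2}
\end{align}
\item[\rm(ii)] $\widehat\nu(f)\ll\ell(f)/f$, where $\ell$ is multiplicative and $\ell(p^v)=Cv^3\min\{p^\eta,C\}^v$. In particular $\ell(f)\ll f^{2\eta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z=X^{\eta/9}$ and $z=z_s=Z^{1/s}$, where $s=1,2,4,\dots$ runs up to the first value with $z_s<3$. Put $A_0=4^{9/\eta}$, and define $\gamma_s$ by
\[
Z^{\gamma_s}=\min\{(2A_0)^s,Z^\eta\}.
\]
Let $P_s$ be the product of the odd primes up to $z$. Let $\rho_s$ be the multiplicative function with $\rho_s(p^v)=\tilde\rho(p^v)$ for $p\mid P_s$, with $\rho_s(p^v)=1$ for odd $p\in(z,z^2]$, and with $\rho_s(p^v)=0$ for all other $p$. Fix a smooth $\phi\ge0$, supported in $[-1,3]$ and equal to $1$ on $[0,2]$. Define
\[
\nu_s(m):=\sum_{d\mid m}\rho_s(d)d^{\gamma_s}\phi\Big(\frac{\log d}{\log Z}\Big)\Bigg(\sum_{e\mid(m/d,\,P_s)}\mu(e)\phi\Big(\frac{\log e}{\log z}\Big)\Bigg)^2\ \ge0 .
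\]
This is a linear combination of the functions $\one_{l\mid m}=l^{-1}\sum_{f\mid l}c_f(m)$ with odd $l\le Z^9$.

Given $m\le X$, let $m_s$ be its largest divisor composed of primes dividing $P_s$. Take the least $s$ with $m_s\le Z$. If $s=1$, the term $d=m_1$ gives $\nu_1(m)\ge\tilde\rho(m_1)$. If $s>1$, then $m_{s/2}>Z$. So we can multiply $m_s$ by odd primes from $(z,z^2]$ to obtain a divisor $d$ of $m$ with $Z<d\le Z^2$. This term gives $\nu_s(m)\ge Z^{\gamma_s}\tilde\rho(m_s)$. The integer $m/m_s$ has at most $9s/\eta$ odd prime factors, counted with multiplicity, and therefore $\tilde\rho(m/m_s)\ll\min\{A_0^s,Z^{\eta/2}\}$. It follows that
\[
\nu:=C\sum_s\big(2^{-s}+Z^{-\eta/2}\big)\nu_s
\]
majorises $\tilde\rho$ on $[1,X]$ for a suitable $C$.

Insert $\phi(t)=\int\widehat\phi(\xi)e^{i\xi t}\,d\xi$ for each of the three occurrences of $\phi$. This expresses $\nu_s$ as an integral of the multiplicative functions
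\[
g(p^v)=\rho_s(p^v)p^{v\zeta}+\epsilon_p\sum_{0\le r<v}\rho_s(p^r)p^{r\zeta},\qquad\zeta=\gamma_s+\frac{i\xi_0}{\log Z}.
\]
Here $\epsilon_p=(1-p^{i\xi_1/\log z})(1-p^{i\xi_2/\log z})$ for $p\mid P_s$, and $\epsilon_p=1$ otherwise. Put $T=1+|\xi_0|+|\xi_1|+|\xi_2|$. Since $\gamma_s\le\min\{\eta,C/\log z\}$, we obtain \eqref{g1} and \eqref{g2}. The moment bounds for $\varpi$ hold because $\widehat\phi$ decays rapidly and $s\ll\log Z$. This proves (i).

The coefficient of $c_{p^v}$ in the local factor of $g$ is $\sum_{r\ge v}(g(p^r)-g(p^{r-1}))p^{-r}$, with the convention $g(p^{-1})=0$. It is $\ll v^3\min\{p^\eta,C\}^vp^{-v}$ for $v\ge1$, and it equals $1+(g(p)-1)/p+O(p^{-2})$ for $v=0$. By Mertens' estimates,
\begin{equation}\label{mertens}
\sum_{p\le y}\frac{\chi(p)}p\ll1\quad(y\ge1),\qquad\sum_{p\le z^2}\frac{\min\{1,T\log p/\log z\}}p\ll\log2T .
\end{equation}
So the product of the constant coefficients over $p\nmid f$ is $\ll T^CC^{\omega(f)}$. Integrating against $\varpi$ gives (ii).
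\end{proof}

\subsection{Proof of Proposition~\ref{P} for $n=2$}

Put $F:=J^{1/20}$ and $Y:=(J/\beta)^{48}$. Split the expansion of $\nu$ into $\nu^{(1)}+\nu^{(2)}+\nu^{(3)}$, according to the ranges $f\le F$, $F<f\le Y$ and $f>Y$. By Lemmas~\ref{R2} and \ref{majorant},
\[
K_J(q,q')\ll|K^{(1)}|+|K^{(2)}|+|K^{(3)}|,\qquad K^{(i)}:=\frac1J\sum_{j\le J}a_{q,q'}(j)\,\nu^{(i)}(2qq'-j).
\]
We estimate $K^{(1)}$ pointwise, $K^{(2)}$ by a high moment, and $K^{(3)}$ as a bilinear form in $q$ and $q'$.

\subsubsection{Small moduli}

Fix $q$ and $q'$. For odd $p$, let $\Lambda_p$ be the measure on $\Z_p$ whose density at $j$ is $(1-\chi(p)/p)\,a(p^{v_p(j)})$. Its total mass is $1+O(p^{-2})$ if $p\nmid M$, and $1+O(1/p)$ otherwise. Let $\Lambda:=\frac\pi4\prod_{p>2}\Lambda_p$. We claim that if $\Phi$ has odd period $f$, then
\begin{equation}\label{AP}
\sum_{j\le J}a(j)\Phi(j)=J\int\Phi\,d\Lambda+O\big(f^2J^{3/4}\Pi(M)\|\Phi\|_\infty\big).
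\end{equation}
To see this, write $a$ as a Dirichlet convolution $\rho*b$. Then $b$ is supported on odd integers, $b(p)=0$ for $p\nmid M$, and $\sum_l|b(l)|l^{-3/4}\ll\Pi(M)$. Counting Gaussian integers in residue classes gives
\[
\sum_{r\le J/l}\rho(r)\Phi(lr)=\frac{\pi J}{4l}\,\E_{u\in\Z[i]}\Phi(l|u|^2)+O\big(f^2(J/l)^{3/4}\|\Phi\|_\infty\big)
\]
for every $l\ge1$, including $l>J$. For odd $p$, the distribution of $|u|^2$ in $\Z_p$ has density $(1-\chi(p)/p)\rho(p^{v_p(\cdot)})$. Multiplying by $b(l)$ and summing over $l$ therefore yields \eqref{AP}. Applying \eqref{AP} to each $c_f$ with $f\le F$, we get
\begin{equation}\label{K1}
K^{(1)}=\int\nu^{(1)}(2M-j)\,d\Lambda(j)+O\big(J^{-1/20}\Pi(M)\big).
\end{equation}

Next we restore the moduli $f>F$. Let $\Gamma(p^v):=\int c_{p^v}(2M-j)\,d\Lambda_p(j)$. If $p\nmid M$, then $\Gamma(p)\ll1/p$ and $\Gamma(p^v)=0$ for $v\ge2$, since the density is constant on the units. If $p\mid M$, each residue class modulo $p^v$ has $\Lambda_p$-measure $\ll(v+1)p^{\lfloor v/2\rfloor-v}$, and so $\Gamma(p^v)\ll vp^{\lfloor v/2\rfloor}$. By Rankin's trick, the error in replacing $\nu^{(1)}$ by $\nu$ in \eqref{K1} is
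\[
\ll F^{-1/8}\prod_{p>2}\Big(\Lambda_p(\Z_p)+\sum_{v\ge1}\ell(p^v)p^{-7v/8}|\Gamma(p^v)|\Big)\ll J^{-1/160}\Pi(M).
\]

It remains to integrate $g(2M-j)$, for $g$ as in Lemma~\ref{majorant}(i). Using \eqref{g1}, we find that up to an error $O(p^{-3/2})$,
\[
\int_{\Z_p}a(p^{v_p(j)})\,g(p^{v_p(2M-j)})\,dj=
\begin{cases}
1+(\chi(p)+g(p)-1)/p&\text{if }\kappa_p=0,\\
1+(a(p)g(p)-1)/p&\text{if }\kappa_p=1,\\
1+(g(p^2)/4-1)/p&\text{if }\kappa_p=2.
\end{cases}
\]
For $g=\tilde\rho$, all three expressions equal $1+(2-\kappa_p)\chi(p)/p$. By \eqref{g2}, the local integral against $\Lambda_p$ for $p\le z^2$ is thus
\[
1+\frac{(1-\kappa_p)\chi(p)}p+O\Big(p^{-3/2}+\frac{\min\{1,T\log p/\log z\}}p\Big).
\]
For $p>z^2$ it is $\Lambda_p(\Z_p)$. The primes $p>z^2$ dividing $M$ have reciprocal sum $\ll\log2s$. So \eqref{mertens} gives
\[
\int g(2M-j)\,d\Lambda(j)\ll(sT)^C\theta(q)\theta(q').
\]
Integrating against $\varpi$, we conclude that
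\begin{equation}\label{small}
K^{(1)}\ll\theta(q)\theta(q')+J^{-1/160}\Pi(M).
\end{equation}

If $J\ge X^{20\eta}$, then $\nu=\nu^{(1)}$ and the proof is finished. So assume that $J<X^{20\eta}$. By Lemma~\ref{R2}, $R(q,q',j)\ll X^\ve r$, where $r^2$ is the largest square dividing $j$. Hence $K_J(q,q')\ll X^\ve$, and this implies \eqref{key} when $\beta\le X^{-1/100}$. In view of \eqref{balanced}, we may from now on assume that
\begin{equation}\label{range}
J<X^{20\eta},\qquad Q\gg X^{1/5},\qquad\beta>X^{-1/100}.
\end{equation}

\subsubsection{Intermediate moduli}

We use the fundamental lemma of Montgomery and Vaughan \cite{MV}. The appendix contains a proof that covers moduli which are not squarefree.

\begin{lemma}\label{MVlemma}
For $1\le i\le r$, let $G_i(m)$ be a linear combination of the functions $e^{2\pi\sqrt{-1}\,am/f_i}$ with $(a,f_i)=1$. Then
\[
\Big|\E\prod_iG_i\Big|\le\frac1{\lcm(f_1,\dots,f_r)}\prod_i\big(f_i\,\E|G_i|^2\big)^{1/2}.
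\]
\end{lemma}

We first separate $a_{q,q'}(j)$ from $q$ and $q'$. Its factor at a prime $p\mid j$ is a linear combination of $1$, $\one_{p\mid q}$, $\one_{p\mid q'}$ and $\one_{p\mid q}\one_{p\mid q'}$. Multiplying out, we obtain
\[
a_{q,q'}(j)=\sum_{\substack{e\mid q,\ e'\mid q'\\e,e'\le J}}a^{e,e'}(j)\qquad(j\le J),
\]
where the real numbers $a^{e,e'}(j)$ do not depend on $q$ or $q'$. They are $\ll J^\ve r$, where $r$ is the largest integer composed of primes dividing $e$ such that $r^2\mid j$. Since $e\le J$, there are $\ll J^\ve$ possible values of $r$. Consequently
\begin{equation}\label{l2}
\sum_{j\le J}a^{e,e'}(j)^2\ll J^{1+\ve}.
\end{equation}

Fix $e$ and $e'$, and put
\[
G_f(m):=\sum_{j\le J}a^{e,e'}(j)c_f(m-j),\qquad H_{e,e'}:=\frac1J\sum_{F<f\le Y}\widehat\nu(f)G_f .
\]
By Parseval's identity modulo $f$, the Cauchy--Schwarz inequality and \eqref{l2}, we have $\E|G_f|^2\ll(J+f)J^{1+\ve}$. Thus for $f>F$,
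\[
J^{-1}|\widehat\nu(f)|\big(f\,\E|G_f|^2\big)^{1/2}\ll\ell(f)J^\ve F^{-1/2}.
\]
Since $2k\eta=1/500$, we also have
\[
\sum_{f_1,\dots,f_{2k}\le Y}\frac{\ell(f_1)\cdots\ell(f_{2k})}{\lcm(f_1,\dots,f_{2k})}
\le\prod_{p\le Y}\Big(1+\sum_{v\ge1}\frac{((v+1)\ell(p^v))^{2k}}{p^v}\Big)\ll(\log2Y)^C .
\]
Lemma~\ref{MVlemma} now gives
\[
\big(\E H_{e,e'}^{2k}\big)^{1/2k}\ll J^{-1/40+\ve}(\log2Y)^C.
\]

For odd $p$, the distribution of $2qq'$ in $\Z_p$ has density $(1-1/p)(v_p(\cdot)+1)$. The product of these densities over $p\le Y$ has $L^2$ norm $\ll(\log2Y)^C$. By the Cauchy--Schwarz inequality, the same bound therefore holds for $\big(\E_{q,q'}H_{e,e'}(2qq')^k\big)^{1/k}$.

To pass to $\langle\cdot\rangle$, expand the $k$-th power over the moduli and apply \eqref{transfer}. There are at most $X^{k\eta}$ terms, each of period at most $X^{k\eta}$ and of size $\ll(JX^\eta)^k$. By \eqref{range}, the total error is $\ll X^{23k\eta-1/5}\ll J^{-k}$. Hence
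\[
\big\langle H_{e,e'}(2qq')^k\big\rangle^{1/k}\ll J^{-1/40+\ve}(\log2Y)^C .
\]

Let $\tau_J(q)$ be the number of divisors of $q$ not exceeding $J$. Each of its moments on a dyadic interval is $\ll(\log2J)^C$. We have
\[
|K^{(2)}|\le\tau_J(q)\tau_J(q')\Big(\sum_{e,e'\le J}H_{e,e'}(2qq')^k\Big)^{1/k}.
\]
By \eqref{holder} and the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{middle}
\sum_{\cS\times\cS'}|K^{(2)}|\ll QQ'\beta^{1-\delta}J^{2/k-1/40+\ve}(\log2Y)^C\ll QQ'\beta^{1-2\delta}J^{-1/200}.
\end{equation}

\subsubsection{Large moduli}

For this range we need cancellation in $q$ and $q'$. So we return to the inequality
\begin{equation}\label{signed}
K_J(q,q')\le C\big(K^{(1)}+K^{(2)}+K^{(3)}\big)
\end{equation}
given directly by Lemmas~\ref{R2} and \ref{majorant}, and sum $K^{(3)}$ over $\cS\times\cS'$ before taking absolute values.

Fix $j\le J$. For any $\mathcal A\subset\cS$ and $\mathcal A'\subset\cS'$, two applications of the Cauchy--Schwarz inequality give
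\begin{equation}\label{box}
\Big|\frac1{QQ'}\sum_{\mathcal A\times\mathcal A'}\nu^{(3)}(2qq'-j)\Big|^4\le\Big\langle\prod_{r,t\in\{1,2\}}\nu^{(3)}(m_{rt})\Big\rangle,\qquad m_{rt}:=2q_rq'_t-j .
\end{equation}
The mean is over all $q_1,q_2\in[Q,2Q)$ and $q_1',q_2'\in[Q',2Q')$. By \eqref{transfer}, replacing it with $\E$ costs $\ll X^{12\eta}/Q\ll X^{-4/25}$. All four moduli exceed $Y$, so by Rankin's trick the resulting mean is
\[
\ll Y^{-1/4}\prod_{p>2}\ \sum_{(v_{rt})\in\Z_{\ge0}^4}\Big(\prod_{r,t}\ell(p^{v_{rt}})p^{v_{rt}/16}\Big)\Big|\E\prod_{r,t}\frac{c_{p^{v_{rt}}}(m_{rt})}{p^{v_{rt}}}\Big| .
\]
We estimate the terms according to $V=\max v_{rt}$. The term with $V=0$ equals $1$.

\medskip
\textbf{Case 1: $V\ge2$.} We have $|c_{p^v}(m)|\le(p^v,m)$, and the event $p^v\mid m_{rt}$ has probability at most $(v+1)p^{-v}$. So the mean is at most $(V+1)^2p^{-V}$. These terms sum to $O(p^{-5/4})$.

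\medskip
\textbf{Case 2: $V=1$ and $p\nmid j$.} Here $\E\,c_p(m_{rt})=-1/p$. Also, any two of the events $p\mid m_{rt}$ occur together with probability at most $p^{-2}$. So the mean is $O(p^{-2})$, and these terms sum to $O(p^{-7/4})$.

\medskip
\textbf{Case 3: $V=1$ and $p\mid j$.} The mean is $O(1/p)$, and these terms sum to $O(1)$.

\medskip
Thus the right hand side of \eqref{box} is $\ll Y^{-1/4}C^{\omega(j)}+X^{-4/25}$. The coefficient $a_{q,q'}(j)\ll J^{1/2+\ve}$ depends on $q$ and $q'$ only through $(q,j)$ and $(q',j)$. So $\cS\times\cS'$ splits into at most $\tau(j)^2$ product sets on which this coefficient is constant. By the choice of $Y$ and \eqref{range},
\begin{equation}\label{large}
\Big|\sum_{\cS\times\cS'}K^{(3)}\Big|\ll QQ'J^2\big(Y^{-1/16}+X^{-1/25}\big)\ll QQ'\beta J^{-1}.
\end{equation}

Summing \eqref{signed} over $\cS\times\cS'$ and using \eqref{small}, \eqref{middle} and \eqref{large} gives \eqref{key}. This completes the proof of Proposition~\ref{P}, and hence of Theorem~\ref{T1}.\qed

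\appendix
\section{Proofs of Lemmas~\ref{Lone} and \ref{MVlemma}}

\begin{proof}[Proof of Lemma~\ref{Lone}]
The function $1*\chi_1$ is non-negative, and the hyperbola method gives $\sum_{l\le x}(1*\chi_1)(l)=xL(1,\chi_1)+O(k\sqrt x)$. By partial summation,
\[
\tfrac12L(1,\chi_1)\log y=\sum_{\sqrt y<l\le y}\frac{(1*\chi_1)(l)}l+O(ky^{-1/4})
\ll\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}\Big(1-\frac{\chi_1(p)}p\Big)^{-1},
\]
since the product is at least $1$. Now apply Mertens' theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{MVlemma}]
The mean vanishes unless, for every $p$, the largest of the exponents $v_i=v_p(f_i)$ is attained at least twice. Suppose that this is so, take absolute values, and integrate over the coordinate $\Z_p$. Estimate two functions with the largest exponent in $L^2(\Z_p)$. For each of the others use $\|G_i\|_\infty\le p^{v_i/2}\|G_i\|_2$. This replaces every $|G_i|$ by its $L^2$ norm in that coordinate, at the cost of a factor $p^{\sum v_i/2-\max v_i}$. Repeating this for each prime proves the lemma.
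\end{proof}

\end{document}
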